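\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem*{assertion*}{Assertion}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Optimal transport between convex polytopes]{A sharp criterion for $C^2$ regularity of optimal transport between convex polytopes}
\author{Claude}
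\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T=\nabla u$ be the optimal transport map between positive H\"older densities on two convex polytopes in $\R^n$. We compare two assertions.

\noindent $\mathbf{(F)}$: $T$ maps facets onto facets, and at each vertex this matching of facets is also induced by a positive definite matrix.

\noindent $\mathbf{(R)}$: $u$ is $C^2$ up to the boundary.

We show that $\mathbf{(F)}\Leftrightarrow\mathbf{(R)}$, with a global $C^{2,\alpha}$ estimate. There is no restriction on the dimension, the angles, or the combinatorial type. We then determine all pairs of polytopes for which $T$ is a diffeomorphism for every choice of densities. A polytope paired with itself has this property if and only if it has no obtuse dihedral angle.
\end{abstract}

\maketitle

\section{Introduction}

We determine when an optimal transport map between convex polytopes is a diffeomorphism up to the boundary. Polytopes are the usual domains in numerical transport, and they also arise in degenerations of Calabi--Yau metrics (see the discussion in \cite{CFT}). Because of their corners, the classical $C^{2,\alpha}$ theory does not apply to them. We work in the following setting.

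\begin{definition}[Brenier map]
Let $P,P^*\subset\R^n$, $n\ge2$, be compact convex polytopes with nonempty interior. Let $f,g$ be strictly positive, H\"older continuous probability densities on $P,P^*$. The \emph{Brenier map} is the unique map $T=\nabla u$, with $u$ convex, that pushes $f\,dx$ forward to $g\,dy$ \cite{Brenier}.
\end{definition}

The potential $u$ is a weak solution of
\begin{equation}\label{eq:MA}
\det D^2u=\frac{f}{g(\nabla u)}\quad\text{in }\mathring P,\qquad \nabla u(P)=P^*.
\end{equation}
The problem is to decide whether $D^2u$ is continuous on the closed polytope.

For arbitrary bounded convex domains, Caffarelli \cite{Caf92} proved that $T$ is a bi-H\"older homeomorphism between the closures. Global $C^{2,\alpha}$ estimates for smooth uniformly convex domains are due to Delano\"e \cite{Delanoe}, Caffarelli \cite{Caf96} and Urbas \cite{Urbas}. They were extended to convex $C^{1,1}$ domains by Chen--Liu--Wang \cite{CLW}, and to convex $C^{1,\beta}$ domains by Collins--Tong \cite{CT}.

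In the presence of corners, $u$ still lies in $W^{2,p}$ for all $p<\infty$, by Savin--Yu \cite{SY} in the plane (for constant densities) and by \cite{CT} in general, but it need not be $C^{1,1}$. Collins--Tong characterized pointwise $C^{1,1}$ regularity for polygons with constant densities. Collins--Firester--Tong \cite{CFT} recently proved pointwise $C^{1,1}$ bounds in all dimensions for a large class of pointed tangent cones with compact automorphism group. They also showed that a Lipschitz Brenier map between polytopes respects the skeleta. At points of $C^{1,1}$ regularity they expect a second order expansion of $u$, and they conjecture that sections cannot degenerate along a noncompact automorphism group. To our knowledge, continuity of $D^2u$ at corners was known only when reflections remove the corners altogether, as in the work of Jhaveri \cite{Jhaveri} on the square and of Chen--Liu--Wang \cite{CLWcube} on the cube. This leaves open even the regular tetrahedron. For the Dirichlet problem on polygons, see Le--Savin \cite{LS}.

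To see what one should expect, linearize \eqref{eq:MA} at the identity map of a planar wedge of angle $\omega$. The result is the Neumann problem, and its first mode gives the approximate solution
\[
\tfrac12r^2+\eps\, r^{\pi/\omega}\cos(\pi\theta/\omega).
\]
If $\omega>\pi/2$, this function is not $C^2$, so there is no linear Schauder theory. It is also not convex near the vertex, however small $\eps\neq0$ is. This suggests that, in the nonlinear problem, a singular mode can be present only if it moves the vertex. Regularity would then be decided by whether $T$ preserves the faces.

We prove that this is so for every pair of polytopes, up to an evident condition of linear algebra. Write $F_i$, $F_j^*$ for the closed facets of $P$, $P^*$, and $\nu_i$, $\xi_j$ for their inner unit normals. Positive definite matrices are always symmetric, and $\R_+=(0,\infty)$.

\begin{assertion*}[$F$]
The facets can be labelled so that $T(F_i)=F_i^*$ for all $i$. Moreover, for every vertex $v$ of $P$ there is a positive definite matrix $A_v$ with
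\begin{equation}\label{eq:vertex}
A_v\,\xi_i\in\R_+\nu_i\qquad\text{whenever }v\in F_i.
\end{equation}
\end{assertion*}

\begin{assertion*}[$R$]
$u\in C^2(P)$. Equivalently, $T:P\to P^*$ is a $C^1$ diffeomorphism.
\end{assertion*}

Condition \eqref{eq:vertex} says that $A_v$ carries the tangent cone of $P$ at $v$ to the corresponding cone of $P^*$, facet by facet. Our main result is the following.

\begin{theorem}\label{thm:main}
\[(F)\Longleftrightarrow(R).\]
Moreover, there is $\alpha_0=\alpha_0(P,P^*)\in(0,1]$ with the following property. If $(F)$ holds, $0<\alpha<\alpha_0$, and
\begin{equation}\label{eq:data}
\|\log f\|_{C^\alpha(P)}+\|\log g\|_{C^\alpha(P^*)}\le\Lambda,
\end{equation}
then
\[
\|T\|_{C^{1,\alpha}(P)}+\|T^{-1}\|_{C^{1,\alpha}(P^*)}\le C(P,P^*,\alpha,\Lambda).
\]
\end{theorem}

If $\xi_i=\nu_i$ for all $i$, then \eqref{eq:vertex} holds with $A_v=\Id$. Thus a Brenier map of any convex polytope onto itself that preserves each facet is a diffeomorphism. In particular, for maps satisfying $(F)$, both expectations of \cite{CFT} recalled above hold along faces of every dimension.

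The criterion also identifies the polytopes on which Caffarelli's boundary regularity theorem holds for all densities.

\begin{theorem}\label{thm:pairs}
For convex polytopes $P,P^*$ the following are equivalent.
\begin{enumerate}
\item[(i)] For all smooth positive densities, $u\in C^2(P)$.
\item[(ii)] For all $\alpha\in(0,\alpha_0)$ and all positive $C^\alpha$ densities, $u\in C^{2,\alpha}(P)$.
\item[(iii)] $P$ and $P^*$ have equally many facets, and these can be labelled so that \eqref{eq:vertex} can be solved at each vertex and $\nu_i\cdot\xi_j\le0$ for all $i\ne j$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:self}
Let $P$ be a convex polytope. Every Brenier map between positive H\"older densities on $P$ is a $C^1$ diffeomorphism of $P$ if and only if all dihedral angles of $P$ are at most $\pi/2$. In particular, this holds for the regular simplex in every dimension.
\end{cor}

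\subsection{Proof strategies}

The substance of Theorem \ref{thm:main} is the implication $(F)\Rightarrow(R)$. It rests on a Liouville theorem for facet-preserving solutions of $\det D^2u=\mathrm{const}$ on a polyhedral cone. By Pogorelov's computation \cite{Pogorelov}, the function $(\Delta u)^{-1/(n-1)}$ is a supersolution of the linearized equation. It satisfies the Neumann condition on the facets, and it is bounded whether or not $D^2u$ is. We show that the faces of codimension two have zero capacity for the linearized operator, without assuming uniform ellipticity. A Hessian bound then follows from the maximum principle. The use of this differential inequality together with the extrinsic distance $x\cdot\nabla u$ comes from Yuan's interior estimate \cite{Yuan}; that distance is also central in \cite{CT}.

To apply the Liouville theorem, we must know that the polytopes do not degenerate under the affine rescalings that normalize the sections of $u$. This amounts to a uniform obliqueness estimate, in the spirit of \cite{Caf96,Urbas,CLW}, which we prove by induction on the number of facets that meet a section. It follows that $T$ is nearly affine at all small scales. A second blow-up, modelled on Simon's proof of the Schauder estimates \cite{Simon}, turns this into a rate. We choose its scale so that the limit is controlled at small distances as well as large ones, which eliminates the singular modes of obtuse corners. The remaining modes of degree two are polynomials, by an adaptation of the argument of Edelen--Li \cite{EL} for non-obtuse cones.

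\subsection{Notation}

Euclidean balls are denoted by $B_r$. For positive definite $Q$ we set $|z|_Q^2=z\cdot Qz$ and $\cE_Q=\{|z|_Q\le1\}$. The polar of a symmetric convex body $Z$ is $Z^\circ$. We write $Z\approx Z'$ if $C^{-1}Z\subset Z'\subset CZ$, and use the same symbol for comparable numbers and comparable positive definite matrices.

\section{Two Liouville theorems on polyhedral cones}

In this section $\cC\subset\R^n$ is a closed convex polyhedral cone with nonempty interior, possibly all of $\R^n$. Its facets have inner unit normals $\nu_i$, and $\cS$ is the set of points that lie on at least two facets. A positive definite matrix $Q$ is \emph{invariant} if each $\nu_i$ is an eigenvector of $Q$. In that case all powers of $Q$ preserve $\cC$ and each of its facets.

\begin{definition}
A \emph{model solution} is a convex function $u\in C^1(\cC)$ such that $T=\nabla u$ is a homeomorphism of $\cC$ that fixes $0$, maps each facet onto itself, and multiplies Lebesgue measure by a positive constant. We write $w(z)=z\cdot Tz\ge0$.
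\end{definition}

The Legendre transform of a model solution is a model solution, with gradient $T^{-1}$.

\begin{theorem}\label{thm:liouville}
Let $u$ be a model solution. Suppose there is $N$ such that, for every $R\ge1$, some invariant $Q$ satisfies
\begin{equation}\label{eq:round}
|z|_Q+|Tz|_{Q^{-1}}\le NR\qquad\text{on }\{w\le R^2\}.
\end{equation}
Then $Tz=Az$ for an invariant matrix $A$.
\end{theorem}

We begin with the behaviour of $u$ away from $\cS$. The normal derivative of $u$ vanishes on each facet. Hence, near a boundary point outside $\cS$, the even reflection of $u$ is $C^1$ and convex, and its gradient is injective and multiplies Lebesgue measure by a constant. Strictly convex Alexandrov solutions of $\det D^2u=\mathrm{const}>0$ are smooth \cite{Figalli}. So $u$ is smooth on $\cC\setminus\cS$, and so are its even reflections.

Let $(u^{ij})=(D^2u)^{-1}$, $L=u^{ij}\partial_{ij}$ and $|\nabla h|_u^2=u^{ij}h_ih_j$. The matrix $(u^{ij})$ is divergence free, and along a facet it has the normal as an eigenvector. Therefore, if $h$ is smooth on $\cC\setminus\cS$ and has zero normal derivative on the facets,
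\begin{equation}\label{eq:ibp}
\int_\cC\zeta\,Lh=-\int_\cC u^{ij}h_i\zeta_j
\end{equation}
for every Lipschitz $\zeta$ with compact support in $\cC\setminus\cS$. This applies to $w$, to $|T|^2$, and to $\tr(QD^2u)$ for invariant $Q$, since these functions are even under the reflections.

\begin{lemma}\label{lem:super}
On $\cC\setminus\cS$ we have
\[
Lw=2n,\qquad L|T|^2=2\Delta u,\qquad L\big((\Delta u)^{-\frac1{n-1}}\big)\le0.
\]
\end{lemma}

\begin{proof}
Differentiating the equation in a direction $e$ gives
\begin{equation}\label{eq:diff}
Lu_e=0,\qquad Lu_{ee}=u^{ia}u^{jb}u_{ije}u_{abe}.
\end{equation}
The first identity yields the formulas for $w$ and $|T|^2$. We claim that $Lu_{ee}\ge\frac n{n-1}|\nabla u_{ee}|_u^2/u_{ee}$. This inequality is affine invariant, so we may assume that $D^2u=\Id$ and $e=e_1$ at the point in question. Then $\sum_{i>1}u_{1ii}=-u_{111}$, and
\[
\sum_{i,j}u_{1ij}^2\ge\Big(1+\frac1{n-1}\Big)u_{111}^2+2\sum_{i>1}u_{11i}^2\ge\frac n{n-1}\sum_iu_{11i}^2.
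\]
Summing the claim over an orthonormal basis and using Cauchy--Schwarz, we get $L\Delta u\ge\frac n{n-1}|\nabla\Delta u|_u^2/\Delta u$. This is the last assertion.
\end{proof}

\begin{lemma}[Zero capacity]\label{lem:cutoff}
There are locally Lipschitz functions $\chi_\eps:\cC\to[0,1]$ that vanish near $\cS$, tend to $1$ on $\cC\setminus\cS$ as $\eps\to0$, and satisfy $\int_X|\nabla\chi_\eps|_u^2\to0$ for every compact $X\subset\cC$.
\end{lemma}

\begin{proof}
By taking products, it is enough to cut off the intersection of two facets. Their normals $\nu_1,\nu_2$ are linearly independent. Put
\[
s(z)=\max\{\nu_1\cdot z,\ \nu_2\cdot z,\ \nu_1\cdot Tz,\ \nu_2\cdot Tz\}.
\]
Since $T$ preserves both facets, the continuous function $s$ vanishes exactly on their intersection. Almost everywhere,
\[
|\nabla s|_u^2\le\sum_{e\in\{\nu_1,\nu_2\}}\big(u_{ee}+u^{ij}e_ie_j\big).
\]
Let $X_t=X\cap\{s\le t\}$ and $e\in\{\nu_1,\nu_2\}$. On a line parallel to $e$, the function $u_e$ is monotone, and on $X_t$ it takes values in $[0,t]$. So the integral of $u_{ee}$ over the part of the line in $X_t$ is at most $t$. The projection of $X_t$ to $e^\perp$ has measure at most $Ct$. Hence $\int_{X_t}u_{ee}\le Ct^2$. The same argument for the Legendre transform, followed by the substitution $y=Tz$, gives $\int_{X_t}u^{ij}e_ie_j\le Ct^2$.

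Thus the integral of $|\nabla\log s|_u^2$ over $X\cap\{t/2\le s\le t\}$ is bounded independently of $t$. Let $\chi_\eps$ be $0$ for $s\le\eps^2$, $1$ for $s\ge\eps$, and affine in $\log s$ in between. Then $\int_X|\nabla\chi_\eps|_u^2\le C/|\log\eps|$.
\end{proof}

\begin{prop}\label{prop:pogorelov}
If $\{w\le1\}$ is bounded and $|T|\le N$ on it, then
\[
\Delta u\le 2n\,4^{n-1}N^2\qquad\text{on }\{w\le1/4\}\setminus\cS.
\]
\end{prop}

\begin{proof}
Set
\[
\eta=\frac12-w+\frac{|T|^2}{2N^2},\qquad a=(2nN^2)^{-\frac1{n-1}},\qquad h=a\eta-(\Delta u)^{-\frac1{n-1}}.
\]
We have $\eta\le1$ on $\{w\le1\}$ and $\eta\le0$ on $\{w=1\}$. Let $\psi=\max(h,0)$ on $\{w<1\}$ and $\psi=0$ elsewhere. Then $\psi$ is locally Lipschitz on $\cC\setminus\cS$, has bounded support, and satisfies $0\le\psi\le a$.

Where $\psi>0$ we have $\Delta u>2nN^2$, so Lemma \ref{lem:super} gives $Lh\ge a(-2n+N^{-2}\Delta u)\ge0$. Apply \eqref{eq:ibp} with $\zeta=\psi\chi_\eps^2$ to get
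\[
\int\chi_\eps^2|\nabla\psi|_u^2\le4\int\psi^2|\nabla\chi_\eps|_u^2\longrightarrow0.
\]
Hence $\psi$ is constant, and therefore zero. Since $\eta\ge1/4$ on $\{w\le1/4\}$, the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Let $R$ and $Q$ be as in \eqref{eq:round}. Proposition \ref{prop:pogorelov} applies to the map $z\mapsto R^{-1}Q^{-1/2}T(RQ^{-1/2}z)$ and to its inverse. It gives $D^2u\approx Q$ on $\{w\le R^2/4\}\setminus\cS$, with constants independent of $R$. So the Hessians at any two points are comparable. Thus $D^2u$ is bounded and $L$ is uniformly elliptic.

Let $\lambda=\tr(QD^2u)$, where $Q$ is now any invariant matrix. By \eqref{eq:diff} and \eqref{eq:ibp},
\begin{equation}\label{eq:weak}
c\int\zeta|D^3u|^2\le-\int u^{ij}\lambda_i\zeta_j
\end{equation}
for Lipschitz $\zeta\ge0$ with compact support in $\cC\setminus\cS$. Use the test functions $\zeta^2\chi_\eps^2$, with $\zeta\in C_c^\infty(\R^n)$, and the bound $|\nabla\lambda|\le C|D^3u|$. This shows that $D^3u$ is square integrable on bounded sets. By Lemma \ref{lem:cutoff}, \eqref{eq:weak} then holds for all Lipschitz $\zeta\ge0$ with compact support in $\cC$.

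So $\mu=\sup\lambda-\lambda$ is a bounded nonnegative weak supersolution of the conormal problem, with infimum zero. If $\cC\ne\R^n$, then $\cC$ is a Lipschitz epigraph, which we may flatten and reflect. The weak Harnack inequality \cite[Theorem 8.18]{GT} therefore gives
\begin{equation}\label{eq:mean}
R^{-n}\int_{\cC\cap B_R}(\sup\lambda-\lambda)\longrightarrow0\qquad\text{as }R\to\infty.
\end{equation}
Testing with $\zeta^2/(\mu+t)$, for $t>0$, gives $\int_{\cC\cap B_R}|\nabla\mu|^2(\mu+t)^{-2}\le CR^{n-2}$. By \eqref{eq:weak}, Cauchy--Schwarz and the limit $t\to0$,
\[
R^{2-n}\int_{\cC\cap B_R}|D^3u|^2\le CR^{1-n}\int_{\cC\cap B_{2R}}|\nabla\mu|\le C\Big(R^{-n}\int_{\cC\cap B_{2R}}\mu^2\Big)^{1/2}\longrightarrow0.
\]

By the Poincar\'e inequality, there are $R_k\to\infty$ and a constant matrix $A$ such that $D^2u(R_k\,\cdot)\to A$ in $L^2(\cC\cap B_1)$. The matrix $A$ is positive definite and $\det A=\det D^2u$. The maps $R_k^{-1}T(R_k\,\cdot)$ preserve the facets and converge to $A$ uniformly on $\cC\cap B_1$, so $A$ is invariant. Now take $Q=A^{-1}$ in \eqref{eq:mean}. We obtain $\sup\tr(A^{-1}D^2u)=n$. Since $\det(A^{-1}D^2u)=1$, equality holds everywhere in the arithmetic-geometric mean inequality, and $D^2u\equiv A$.
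\end{proof}

\subsection{The linearized problem}

Call $\gamma\ge0$ an \emph{exponent} of $\cC$ if $\gamma(\gamma+n-2)$ is a Neumann eigenvalue of $\cC\cap S^{n-1}$. The exponents form a discrete set. Edelen--Li \cite{EL} proved that a non-obtuse cone has no exponent in $(1,2)$, and that its Neumann harmonic functions of degree two are polynomials. Obtuse cones can have exponents in $(1,2)$, and we exclude these by a regularity hypothesis. The proof follows theirs in combining an induction over tangent cones with a Bochner formula for the Hessian.

\begin{prop}\label{prop:linear}
Let $\beta,\tau\in(0,1)$. Suppose that $\cC$ has no exponent in $(2,2+\beta]$, and that no tangent cone of $\cC$, including $\cC$ itself, has an exponent in $[2-\tau,2)$. Let $v\in C^{1,1-\tau}_{\loc}(\cC)$ be harmonic, with zero normal derivative on the facets, and suppose that $|\nabla v|\le C(1+|z|)^{1+\beta}$. Then $v$ is a polynomial of degree at most two.
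\end{prop}

\begin{proof}
We first show that every Neumann harmonic function $v\in C^{1,1-\tau}(\cC\cap B_1)$ satisfies
\begin{equation}\label{eq:linearC11}
|D^2v|\le C\|v\|_{L^2(\cC\cap B_1)}\qquad\text{on }\mathring\cC\cap B_{1/8}.
\end{equation}
Only the hypothesis on $\tau$ is used here. We induct on the number of facets, the case $\cC=\R^n$ being the interior estimate.

Let $z\in\mathring\cC\cap B_{1/8}$. Let $p$ be its orthogonal projection to $V=\cC\cap(-\cC)$, and put $r=|z-p|$. The vector $\nabla v(p)$ is orthogonal to every $\nu_i$. So if $\ell$ is the tangent affine function of $v$ at $p$, then $\tilde v=v-\ell$ is Neumann harmonic. Expand $\tilde v$ about $p$ in Neumann eigenfunctions of $\cC\cap S^{n-1}$. On the sphere of radius $\rho$, a coefficient with exponent $\gamma$ is a constant multiple of $\rho^\gamma$. Since $\tilde v=O(\rho^{2-\tau})$, only exponents $\gamma\ge2$ occur. In particular $\tilde v$ is orthogonal to $\ell$ on these spheres, and
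\[
\|\tilde v\|_{L^2(\cC\cap B_{2r}(p))}\le(4r)^{2+n/2}\|v\|_{L^2(\cC\cap B_{1/2}(p))}.
\]
At each point of the compact set $\cC\cap V^\perp\cap S^{n-1}$, the tangent cone has fewer facets than $\cC$. Cover this set by finitely many small balls and apply the inductive hypothesis to $r^{-2}\tilde v(p+r\,\cdot)$. This gives \eqref{eq:linearC11} at $z$.

Now let $v$ be as in the statement, and subtract its tangent affine function at $0$. The growth bound excludes all exponents larger than $2+\beta$ from its expansion, so $v$ is homogeneous of degree two. By \eqref{eq:linearC11}, the function $h=|D^2v|^2$ is bounded. It is homogeneous of degree zero and satisfies $\Delta h=2|D^3v|^2$. By reflection, it is smooth off $\cS$ and has zero normal derivative on the facets.

Let $\zeta$ be a radial cutoff function, so that $\nabla h\cdot\nabla\zeta=0$. Let $\chi_\eps$ be given by Lemma \ref{lem:cutoff} for the model solution $|z|^2/2$. Integrating $\zeta^2\chi_\eps^2\Delta h$ by parts, and using $|\nabla h|\le C|D^3v|$, we get
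\[
\int\zeta^2\chi_\eps^2|D^3v|^2\le C\int\zeta^2|\nabla\chi_\eps|^2\longrightarrow0.
\]
Hence $D^3v=0$.
\end{proof}

\section{The implication $(F)\Rightarrow(R)$}

Fix a labelling of the facets for which \eqref{eq:vertex} can be solved at each vertex. There are finitely many labellings, so it suffices to prove the estimate of Theorem \ref{thm:main} for this one.

By \eqref{eq:vertex} we have $\nu_i\cdot\xi_i>0$, so we can define the linear reflections
\[
R_iz=z-2\,\frac{\nu_i\cdot z}{\nu_i\cdot\xi_i}\,\xi_i.
\]
For a set $J$ of indices let $F_J=P\cap\bigcap_{j\in J}F_j$, and put
\[
C_J=\bigcap_{j\in J}\{\nu_j\cdot z\ge0\},\qquad C_J^*=\bigcap_{j\in J}\{\xi_j\cdot y\ge0\}.
\]
Call a positive definite $Q$ \emph{$J$-invariant} if $R_j\cE_Q=\cE_Q$ for all $j\in J$. This is equivalent to $Q\xi_j\in\R_+\nu_j$ for all $j\in J$.

If $F_J\ne\emptyset$, then $F_J$ contains a vertex, so there is a $J$-invariant matrix $A_J$. Fix one, and define the model cone
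\[
\cC_J=A_J^{1/2}C_J=A_J^{-1/2}C_J^*.
\]
For any $J$-invariant $Q$, the matrix $\tilde Q=A_J^{-1/2}QA_J^{-1/2}$ is invariant for $\cC_J$. Hence $M=\tilde Q^{1/2}A_J^{1/2}$ satisfies
\begin{equation}\label{eq:normalize}
M^tM=Q,\qquad MC_J=M^{-t}C_J^*=\cC_J,
\end{equation}
and respects the labels of the facets. So an invariant ellipsoid can be turned into a ball without changing the model cone.

Consider the finitely many cones $\cC_J$ for which $J$ is the set of facets through some point of $P$. Let $2+\alpha_0$ be their smallest exponent larger than $2$. Since $\R^n$ is among them, $\alpha_0\le1$. Fix $\tau\in(0,1)$ such that none of their tangent cones has an exponent in $[2-\tau,2)$.

Fix $\alpha\in(0,\alpha_0)$ and $\Lambda$. Let $\cT$ be the class of Brenier maps that satisfy $T(F_i)=F_i^*$ for all $i$ and whose densities satisfy \eqref{eq:data}. All constants below are uniform over $\cT$.

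\subsection{Sections}

For $x,z\in P$ set
\begin{gather*}
b(z,x)=u(z)-u(x)-Tx\cdot(z-x),\\
d(x,z)^2=(z-x)\cdot(Tz-Tx)=b(z,x)+b(x,z).
\end{gather*}
For any three points,
\begin{equation}\label{eq:three}
b(q,z)=b(q,x)+b(x,z)-(Tz-Tx)\cdot(q-x).
\end{equation}
We use the boundary theory on general convex domains in the following form.

\begin{theorem}[Caffarelli \cite{Caf92,Caf96}; see also \cite{JS}]\label{thm:caffarelli}
The potential $u$ is in $C^1(P)$, and $T:P\to P^*$ is a homeomorphism whose inverse is the Brenier map from $g$ to $f$. There is $K=K(n,\Lambda)\ge1$ such that
\begin{equation}\label{eq:caffarelli}
|(z-x)\cdot(Tz'-Tx)|\le K\max\{b(z,x),b(z',x)\}\qquad\text{for all }x,z,z'\in P.
\end{equation}
The same holds for $T^{-1}$.
\end{theorem}

Inequality \eqref{eq:caffarelli} combines two standard properties of centered sections, both listed in \cite[Section 2.2]{CT}. The set $\{b(\cdot,x)\le h\}$ lies in the centered section $S$ of height $Ch$ at $x$, and on $S$ the gradient varies within $Ch(S-x)^\circ$.

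From \eqref{eq:caffarelli} we get, with $\kappa=2\sqrt K$,
\begin{equation}\label{eq:quasi}
b(z,x)\le d(x,z)^2\le Kb(z,x),\qquad d(z,z')\le\kappa\max\{d(x,z),d(x,z')\}.
\end{equation}
The function $\phi(t)=b(x+t(z-x),x)$ satisfies $t\phi'(t)=d(x,x+t(z-x))^2$. So \eqref{eq:quasi} gives $(1+\delta)\phi\le t\phi'\le K\phi$, where $\delta=1/K$. Integrating,
\begin{equation}\label{eq:growth}
t^K\phi(1)\le\phi(t)\le t^{1+\delta}\phi(1)\qquad\text{for }0\le t\le1.
\end{equation}
Define $D_r(x)=\{z\in P:d(x,z)\le r\}$, and the symmetric convex bodies
\[
Z_r(x)=\conv\big(\pm(D_r(x)-x)\big),\qquad Z_r^*(x)=\conv\big(\pm(T(D_r(x))-Tx)\big).
\]

\begin{lemma}\label{lem:sections}
The following hold, with constants depending only on $K$ and $t$.
\begin{enumerate}
\item[(a)] $Z_r^*(x)\subset Kr^2Z_r(x)^\circ$.
\item[(b)] If $d(x,z)\le tr$ and $r/t\le s\le tr$, then $Z_s(z)\approx Z_r(x)$.
\item[(c)] We have
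\begin{gather*}
P\cap(x+tZ_r(x))\subset D_{Cr}(x),\\
P^*\cap(Tx+tr^2Z_r(x)^\circ)\subset T(D_{Cr}(x)).
\end{gather*}
If $t\le1/K$, one can take $C=1$.
\item[(d)] If $s\le r$, $z\in D_s(x)$ and $p\in D_r(x)$, then
\[
|(p-x)\cdot(Tz-Tx)|+|(z-x)\cdot(Tp-Tx)|\le C(s/r)^\delta r^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:caffarelli}. For (b), \eqref{eq:quasi} gives $D_s(z)\subset D_{\kappa tr}(x)$, while \eqref{eq:quasi} and \eqref{eq:growth} give $D_{\kappa tr}(x)-x\subset C(D_r(x)-x)$. Hence $Z_s(z)\subset2CZ_r(x)$, and the reverse inclusion is proved in the same way.

For (c), let $z\in P\cap(x+tZ_r(x))$ with $d(x,z)>r$. Choose $z'=x+\sigma(z-x)$, $\sigma\in(0,1)$, with $d(x,z')=r$. By (a), $r^2\le\sigma tKr^2$. This is impossible if $tK\le1$. Otherwise \eqref{eq:growth} gives $d(x,z)^2\le K(tK)^Kr^2$. The second inclusion follows by the same argument along a segment in $P^*$.

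For (d), let $y=Tz-Tx$, $\sigma=s/r$ and $q=x+\sigma(p-x)$. By \eqref{eq:three} and \eqref{eq:growth},
\[
\sigma\, y\cdot(p-x)\le b(q,x)+b(x,z)\le2\sigma^{1+\delta}r^2.
\]
Exchanging $x$ and $z$, and using $d(z,p)\le\kappa r$, we get $-y\cdot(p-z)\le C\sigma^\delta r^2$. Since $y\cdot(z-x)\ge0$, this bounds the first term in (d). The second term is the first term for $T^{-1}$.
\end{proof}

Taking $r$ in (d) so large that $D_r(x)=P$, we obtain
\begin{equation}\label{eq:holder}
|z-x|+|Tz-Tx|\le Cd(x,z)^\delta.
\end{equation}
So there is $r_0\in(0,1)$ such that the facets that meet any one set $D_{r_0}(x)$ have a common point.

\subsection{Uniform obliqueness}

We now show that $Z_r(x)$ is always comparable to an ellipsoid that is invariant under the reflections in the nearby facets. The first lemma reduces this to a bound on each reflection separately.

\begin{lemma}\label{lem:invariant}
Let $r\le r_0$. Suppose that, for each $j\in J$, the facet $F_j$ meets $D_r(x)$ and $R_jZ_r(x)\subset NZ_r(x)$. Then the following hold, with constants depending on $N$.
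\begin{enumerate}
\item[(a)] $Z_r(x)\approx r\cE_Q$ for some $J$-invariant $Q$.
\item[(b)] $D_{Cr}(x)$ meets either $F_J$ or a facet $F_i$ with $i\notin J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $R_j$, $j\in J$, are isometries of $|\cdot|_{A_J}$, so they generate a bounded group $G$. Fix finitely many words in the $R_j$ that form a basis of the linear span of $G$. Every element of $G$ is a combination of these words with bounded coefficients, and hence maps $Z_r(x)$ into $CZ_r(x)$. So the convex hull of $G\cdot Z_r(x)$ is $G$-invariant and comparable to $Z_r(x)$. Its John ellipsoid proves (a).

For (b), apply the map $r^{-1}M$, with $M$ as in \eqref{eq:normalize}. Then $Z_r(x)$ becomes comparable to $B_1$, and the hyperplanes of the $F_j$, $j\in J$, acquire the fixed normals of $\cC_J$. These hyperplanes have a common point, and each lies at bounded distance from $x$. So their intersection lies at bounded distance from $x$. In the original coordinates, it contains a point $p\in x+CZ_r(x)$. Either $p\in F_J$, or the segment from $x$ to $p$ leaves $P$ through a facet $F_i$ with $i\notin J$. In both cases we conclude by Lemma \ref{lem:sections}(c).
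\end{proof}

\begin{prop}\label{prop:oblique}
There is $N$ such that $R_iZ_r(x)\subset NZ_r(x)$ whenever $x\in F_i$ and $r\le r_0$.
\end{prop}

\begin{proof}
Let $J$ index the facets that meet $D_r(x)$. We induct on $m=|J|$.

Suppose $m=1$. The set $S=\{b(\cdot,x)\le r^2/K\}$ lies in $D_r(x)$, and $D_r(x)-x\subset K(S-x)$ by convexity. Since $Tx\in F_i^*$, we have $\xi_i\cdot(Tz-Tx)\ge0$ for all $z\in P$. So $b(\cdot,x)$ does not increase in the direction $-\xi_i$. The ray from a point $z\in S$ in this direction therefore stays in $S$ until it leaves $P$, which it must do through $F_i$. The exit point is $x+\frac12(\Id+R_i)(z-x)$. Thus $\frac12(\Id+R_i)$ preserves $S-x$, and we can take $N=2K+1$.

Now let $m\ge2$, and set $\theta(z)=\max_{j\in J}d(z,F_j)$. Suppose that
\begin{equation}\label{eq:fewer}
p\in F_j\cap D_{r/\kappa}(x),\qquad s\le r/\kappa,\qquad s<\theta(p).
\end{equation}
Then $D_s(p)$ lies in $D_r(x)$ and meets fewer than $m$ facets. By induction, $R_jZ_s(p)\subset N'Z_s(p)$ for a fixed $N'$. In view of Lemma \ref{lem:sections}(b), it is therefore enough to find a point
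\begin{equation}\label{eq:goal}
z\in F_i\cap D_{r/\kappa}(x)\qquad\text{with}\qquad\theta(z)\ge cr.
\end{equation}

We first claim that, for a small constant $\eta>0$,
\begin{equation}\label{eq:claim}
z\in D_{r/\kappa^3}(x),\quad\theta(z)\le\eta r\qquad\Longrightarrow\qquad d(z,F_J)\le C\theta(z).
\end{equation}
Start from $z_0=z$. As long as it is possible, choose $z_{l+1}$ with $d(z_l,z_{l+1})\le\theta(z_l)$ and $\theta(z_{l+1})<\theta(z_l)/\kappa$. By \eqref{eq:quasi} and downward induction on $l$, we have $d(z_l,z_{l'})\le\kappa\theta(z_l)$ for $l<l'$. If the process is infinite, or reaches a zero of $\theta$, it produces a point of $F_J$ within distance $\kappa\theta(z)$ of $z$.

Otherwise it stops at a point $z'$ such that $s=\theta(z')\in(0,\theta(z)]$ and $\theta\ge s/\kappa$ on $D_s(z')$. For $\eta$ small, $z'\in D_{r/\kappa^2}(x)$. Each $F_j$, $j\in J$, contains a point $p_j\in D_s(z')$, and \eqref{eq:fewer} holds for $p_j$ with the radius $s/(2\kappa)$. By Lemma \ref{lem:sections}(b), $R_jZ_s(z')\subset CZ_s(z')$ for all $j\in J$, with $C$ independent of $\eta$. Now apply Lemma \ref{lem:invariant}(b). For $\eta$ small, $D_{Cs}(z')$ lies in $D_r(x)$, so it meets no facet outside $J$. It therefore meets $F_J$, which proves \eqref{eq:claim}.

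By \eqref{eq:claim}, either $z=x$ satisfies \eqref{eq:goal}, or there is a point $x'\in F_J\cap D_{r/\kappa^4}(x)$. Assume the latter. The facets through $x'$ are exactly those in $J$, so the tangent cone of $F_i$ at $x'$ is $C_J\cap\nu_i^\perp$. This cone has dimension $n-1$, and it is invariant under translation by $V=\bigcap_{j\in J}\nu_j^\perp$, which has dimension at most $n-2$. The span of $\{\xi_j\}_{j\in J}$ is the $A_J$-orthogonal complement of $V$. So the cone contains a vector $e\ne0$ in this span.

The ray $x'+te$ stays in $F_i$ until it reaches a facet outside $J$, and by then it has left $D_r(x)$. Hence it contains a point $z\in F_i$ with $d(z,x')=r/\kappa^4$, and this point lies in $D_{r/\kappa^3}(x)$. For $p\in F_J$, both $Tp$ and $Tx'$ lie on every $F_j^*$, $j\in J$. Thus $(Tp-Tx')\cdot e=0$, and \eqref{eq:three} gives
\[
d(z,p)^2\ge b(z,p)=b(z,x')+b(x',p)\ge\frac{r^2}{K\kappa^8}.
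\]
So $d(z,F_J)\ge cr$. By \eqref{eq:claim}, the point $z$ satisfies \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:density}
For $r\le r_0$, the conclusions of Lemma \ref{lem:invariant} hold with uniform constants for every set $J$ of facets that meet $D_r(x)$. Moreover, $Z_r^*(x)\approx r^2Z_r(x)^\circ$.
\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{prop:oblique} and Lemma \ref{lem:sections}(b). For the second, let $J$ index all the facets that meet $D_r(x)$, and write $Z_r(x)\approx r\cE_Q$ with $Q$ $J$-invariant. By Lemma \ref{lem:sections}(c), the set $P^*\cap(Tx+cr\cE_Q^\circ)$ lies in $T(D_r(x))$, so it meets only the facets $F_j^*$ with $j\in J$. It therefore contains $Tx+(C_J^*\cap cr\cE_Q^\circ)$. By \eqref{eq:normalize}, $M^{-t}Z_r^*(x)$ contains $\pm(\cC_J\cap B_{cr})$, and hence a ball $B_{c'r}$. This is one inclusion. The other is Lemma \ref{lem:sections}(a).
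\end{proof}

\subsection{Blow-ups}

Given $p\in P$, $r>0$ and an invertible matrix $M$, consider the rescaled map
\begin{equation}\label{eq:rescale}
\tilde T(z)=r^{-1}M^{-t}\big(T(p+rM^{-1}z)-Tp\big).
\end{equation}
It is the gradient of a convex function. The rescaling divides $d$ by $r$ and preserves \eqref{eq:caffarelli}.

\begin{prop}\label{prop:blowup}
Let $T_k\in\cT$, $x_k\in P$ and $r_k\to0$. After passing to a subsequence, there are points $p_k$ with $d_k(x_k,p_k)=O(r_k)$, all lying on exactly the same set $J$ of facets, and matrices $M_k$, such that the maps $\tilde T_k$ of \eqref{eq:rescale} have the following properties.
\begin{enumerate}
\item[(a)] Inside any fixed ball, and for large $k$, the domain and the range of $\tilde T_k$ coincide with $\cC_J$, and $\tilde T_k$ maps each facet of $\cC_J$ into itself.
\item[(b)] For each $R$, the rescaled sets $D_{Rr_k}(p_k)$ are uniformly bounded.
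\item[(c)] $\tilde T_k$ and $\tilde T_k^{-1}$ converge to the identity locally uniformly on $\cC_J$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that each sequence $d_k(x_k,F_j)/r_k$ is either bounded or tends to infinity. Let $J$ index the bounded ones. By Corollary \ref{cor:density} there are $p_k\in F_J$ with $d_k(x_k,p_k)=O(r_k)$, and $J$-invariant matrices $Q_k$ with $Z_{r_k}(p_k)\approx r_k\cE_{Q_k}$. Choose $M_k$ as in \eqref{eq:normalize}, and work in the rescaled coordinates.

Now $Z_1(0)\approx B_1$. By Lemma \ref{lem:sections}(a) and (b), the set $D_R(0)$ and its image lie in $B_{C(R)}$. Conversely, by Lemma \ref{lem:sections}(c), the parts of the domain and of the range inside $B_R$ lie in $D_{C(R)}(0)$ and in its image. For large $k$ these sets meet no facet outside $J$. This proves (a) and (b).

On bounded sets, Lemma \ref{lem:sections}(d) gives
\[
|\tilde T_kz-\tilde T_kz'|\le Cd(z,z')^\delta\le C|z-z'|^{\delta/2},
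\]
and likewise for the inverses. So a subsequence converges locally uniformly, together with the inverses, to a homeomorphism $T_\infty$ of $\cC_J$. It is the gradient of a convex function, fixes $0$ and preserves each facet. By \eqref{eq:holder}, the rescaled densities, divided by their values at $0$, tend to $1$ locally uniformly. The map $\tilde T_k$ pushes the first of these to $c_k$ times the second. The inclusions above bound $c_k$ away from zero and infinity. Thus $T_\infty$ is the gradient of a model solution.

Finally, fix $R\ge1$. By Corollary \ref{cor:density}, we have $Z_{2R}(0)\approx R\cE_{Q}$ and $Z_{2R}^*(0)\approx R\cE_{Q}^\circ$ for a matrix $Q=Q_{R,k}$ that is invariant for $\cC_J$. The constants are independent of $R$. For fixed $R$, these matrices and their inverses are bounded, by Lemma \ref{lem:sections}(b). Passing to a limit gives \eqref{eq:round}. By Theorem \ref{thm:liouville}, $T_\infty$ is an invariant matrix $A$. Replacing $M_k$ by $A^{1/2}M_k$ yields (c).
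\end{proof}

\subsection{Decay of the excess}

We measure the distance from $T$ to affine maps by
\[
E(x,r)=\inf_A\ \sup_{z\in D_r(x)}\frac{|Tz-Tx-A(z-x)|_{A^{-1}}}{r},
\]
where $A$ ranges over the positive definite matrices. This quantity is unchanged by \eqref{eq:rescale}. Let $\eps(r)$ be the supremum of $E(x,r)$ over $x\in P$ and $T\in\cT$. We will use the identity
\begin{equation}\label{eq:square}
|Tz-Tx-A(z-x)|_{A^{-1}}^2=|Tz-Tx|_{A^{-1}}^2+|z-x|_A^2-2d(x,z)^2.
\end{equation}
Taking $r\cE_A$ to be the John ellipsoid of $Z_r(x)$, we see from Lemma \ref{lem:sections}(a) that $\eps$ is bounded. By Proposition \ref{prop:blowup},
\begin{equation}\label{eq:flat}
\eps(r)\to0\qquad\text{as }r\to0.
\end{equation}

\begin{prop}\label{prop:decay}
Let $0<\beta<\alpha_0$. Suppose that, uniformly over $\cT$, $x$ and $r$,
\begin{equation}\label{eq:osc}
\osc_{D_r(x)}\log f+\osc_{T(D_r(x))}\log g\le Cr^\beta.
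\end{equation}
Then $\eps(r)\le Cr^\beta$ for all $r\le1$.
\end{prop}

\begin{proof}
Suppose instead that $\eps(\rho_k)\ge k\rho_k^\beta$ for some $\rho_k\le1$. The weight $\omega(t)=\max\{t^\beta,t^{-\tau}\}$ satisfies $\omega\ge1$ and $\omega(st)\le\omega(s)\omega(t)$. Choose $r_k\in(0,1]$ at which $\eps(r)/\omega(r/\rho_k)$ is at least half of its supremum over $(0,1]$, and put $\eps_k=\eps(r_k)$. Then
\begin{equation}\label{eq:choice}
\eps_k\ge\tfrac k2\,r_k^\beta,\qquad\eps(tr_k)\le2\omega(t)\eps_k\quad\text{for }0<t\le1/r_k.
\end{equation}
Hence $r_k\to0$, and $\eps_k\to0$ by \eqref{eq:flat}. Choose $T_k\in\cT$ and $x_k$ with $E(x_k,r_k)\ge\eps_k/2$. Rescale as in Proposition \ref{prop:blowup}, and write $\cC=\cC_J$.

Fix $t,R>0$. For large $k$ and all $z\in\cC\cap B_R$, the rescaled set $D_{2t}(z)$ contains $\cC\cap B_t(z)$. Take a matrix $A$ for which the supremum in the definition of the excess on $D_{2t}(z)$ is at most $3\omega(2t)\eps_k$. This number is at most $1$ for large $k$, so \eqref{eq:square} gives $A\le C\,\Id$. Consequently there is an affine map $\ell$, with symmetric linear part, such that
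\begin{equation}\label{eq:campanato}
|\tilde T_k-\ell|\le C\,t\,\omega(t)\,\eps_k\qquad\text{on }\cC\cap B_t(z).
\end{equation}
Here $C$ depends only on $\cC$.

Let $\ell_k$ be this map for $z=0$ and $t=1$. The normal component of $\tilde T_k$ vanishes on each facet, so that of $\ell_k$ is $O(\eps_k)$ on each facet inside $B_1$. Affine maps with symmetric linear part form a finite-dimensional space. We may therefore change $\ell_k$ by $O(\eps_k)$ within this space so that its normal component vanishes on every facet. Set
\[
W_k=\frac{\tilde T_k-\ell_k}{\eps_k}.
\]
Compare the affine maps in \eqref{eq:campanato} at consecutive dyadic scales and sum the differences. For fixed $t,R$ and large $k$ this gives
\begin{align*}
\sup_{\cC\cap B_t}|W_k|&\le Ct^{1+\beta}&&\text{for }t\ge1,\\
\osc_{\cC\cap B_t(z)}W_k&\le C(R)\,t^{1-\tau}&&\text{for }t\le1,\ z\in\cC\cap B_R.
\end{align*}
So a subsequence of $W_k$ converges locally uniformly to a gradient $\nabla v$. The function $v$ lies in $C^{1,1-\tau}_{\loc}(\cC)$, has zero normal derivative on the facets, and satisfies $|\nabla v|\le C(1+|z|)^{1+\beta}$.

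By \eqref{eq:osc} and \eqref{eq:choice}, the rescaled densities, divided by their values at $0$, equal $1+o(\eps_k)$ on bounded sets. Let $\zeta\in C_c^\infty(\mathring\cC)$ have integral zero. The push-forward condition gives $\int\zeta\circ\tilde T_k=o(\eps_k)$, while $\int\zeta\circ\ell_k=0$ for large $k$. Subtracting, dividing by $\eps_k$ and letting $k\to\infty$, we find $\int\nabla\zeta\cdot\nabla v=0$. Hence $\Delta v$ is constant.

After subtracting a multiple of $|z|^2$, Proposition \ref{prop:linear} shows that $\nabla v$ is affine. So on bounded sets $\tilde T_k$ differs by $o(\eps_k)$ from the affine map $\ell_k+\eps_k\nabla v$, whose linear part is symmetric and tends to $\Id$. By Proposition \ref{prop:blowup}(b), $E(x_k,r_k)=o(\eps_k)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of $(F)\Rightarrow(R)$ and of the estimate in Theorem \ref{thm:main}]
By \eqref{eq:holder}, condition \eqref{eq:osc} holds with $\beta=\alpha\delta$. Fix $x\in P$ and let $s_j=2^{-j}r_0$. By Proposition \ref{prop:decay} there are positive definite matrices $H_j$ with
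\begin{equation}\label{eq:dyadic}
|Tz-Tx-H_j(z-x)|_{H_j^{-1}}\le Cs_j^{1+\beta}\qquad\text{on }D_{s_j}(x).
\end{equation}
By \eqref{eq:square}, we have $Z_{s_j}(x)\subset Cs_j\cE_{H_j}$ and $Z_{s_j}^*(x)\subset Cs_j\cE_{H_j}^\circ$. Corollary \ref{cor:density} then gives $Z_{s_j}(x)\approx s_j\cE_{H_j}$. By Lemma \ref{lem:sections}(b), it follows that $H_0\approx\Id$ and $H_{j+1}\approx H_j$. Subtracting two consecutive instances of \eqref{eq:dyadic} on $D_{s_{j+1}}(x)$, we obtain
\[
\big\|H_j^{-1/2}H_{j+1}H_j^{-1/2}-\Id\big\|\le Cs_j^\beta.
\]
These errors are summable. Hence $H_j\approx\Id$ uniformly in $j$, and the $H_j$ converge to a matrix $H(x)$ with $\|H_j-H(x)\|\le Cs_j^\beta$.

In particular $|z-x|+|Tz-Tx|\le Cd(x,z)$. Since $d(x,z)^2\le|z-x|\,|Tz-Tx|$, the three quantities $|z-x|$, $|Tz-Tx|$ and $d(x,z)$ are comparable. So \eqref{eq:osc} holds with $\beta=\alpha$. Repeating the argument with this exponent gives
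\[
|Tz-Tx-H(x)(z-x)|\le C|z-x|^{1+\alpha}\qquad\text{for all }x,z\in P,
\]
with $H(x)\approx\Id$. On a convex body, this implies the $C^{1,\alpha}$ bound for $T$, and then the bound for $T^{-1}$.
\end{proof}

\section{The implication $(R)\Rightarrow(F)$, and regularity for all densities}

\begin{proof}[Proof of $(R)\Rightarrow(F)$]
If $u\in C^2(P)$, then $D^2u$ is positive definite on $P$ by \eqref{eq:MA}. As $T$ is a homeomorphism, $D^2u(x)$ maps the tangent cone of $P$ at $x$ onto the tangent cone of $P^*$ at $Tx$. The relatively open facets are the connected components of the set where the tangent cone is a half-space. So $T$ maps facets onto facets, and we label them accordingly. On the relative interior of $F_i$, the matrix $D^2u$ maps $\{\nu_i\cdot z\ge0\}$ onto $\{\xi_i\cdot y\ge0\}$. This means that $D^2u\,\xi_i\in\R_+\nu_i$. By continuity, \eqref{eq:vertex} holds with $A_v=D^2u(v)$.
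\end{proof}

This completes the proof of Theorem \ref{thm:main}. In the next proof we use that Theorem \ref{thm:caffarelli} and \eqref{eq:holder} do not require $T$ to preserve the facets.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Assume (iii). Let $x\in F_i$, and suppose that $y=Tx$ is not in $F_i^*$. Since $\nu_i\cdot\xi_j\le0$ for $j\ne i$, the point $y'=y-t\nu_i$ lies in $P^*$ for small $t>0$. With $x'=T^{-1}y'$ we get
\[
d(x,x')^2=-t\,\nu_i\cdot(x'-x)\le0,
\]
which contradicts \eqref{eq:holder}. So $T(F_i)\subset F_i^*$, and the same argument applies to $T^{-1}$. Thus $(F)$ holds for all densities, and Theorem \ref{thm:main} gives (ii). Clearly (ii) implies (i).

Assume (i). Then $(F)$ holds for all smooth positive densities. Along a line segment joining two such pairs of densities, the Brenier maps are equicontinuous by \eqref{eq:holder}. By uniqueness they vary continuously in the uniform norm. So the induced bijection of facets does not depend on the densities, and we use it as the labelling. Then \eqref{eq:vertex} can be solved at each vertex.

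Let $i\ne j$, and take points $x$ and $y_0$ in the relative interiors of $F_i$ and $F_j^*$. Let $f$ be constant, and let $g_k$ be smooth positive densities that converge weakly to the Dirac mass at $y_0$. The Brenier maps $T_k$ converge to $y_0$ in measure. Along a subsequence, $T_k\to y_0$ almost everywhere and $T_kx\to y$ for some $y\in F_i^*$. By monotonicity, $(y_0-y)\cdot(z-x)\ge0$ for almost every $z\in P$. Hence $y=y_0-t\nu_i$ with $t\ge0$, and $t>0$ because $y_0\notin F_i^*$. Since $y\in P^*$,
\[
0\le\xi_j\cdot(y-y_0)=-t\,\nu_i\cdot\xi_j.
\]
This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:self}]
When $P^*=P$, equal densities give $T=\Id$. So the labelling found in the last proof has $\xi_i=\nu_i$, and for this labelling \eqref{eq:vertex} holds with $A_v=\Id$. Thus all Brenier maps of $P$ are diffeomorphisms if and only if $\nu_i\cdot\nu_j\le0$ for all $i\ne j$. For adjacent facets, this inequality says that the dihedral angle is at most $\pi/2$. It is classical that, if it holds for all adjacent facets, then it holds for all pairs of distinct facets \cite[Part I, Chapter 6]{Vinberg}.
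\end{proof}

\end{document}
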